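\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\J}{\mathcal J}
\newcommand{\R}{\mathbb R}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Sol}{\operatorname{Sol}_{\B}(\A)}
\newcommand{\Zc}{\mathcal Z_{\B}(\A)}
\newcommand{\Jon}{\mathcal P_{\B}(\A)}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{theorem*}{Theorem}

\title[Compact orbifolds and conformal subnets]{Balanced tensor categories of representations of compact orbifolds and conformal subnets}
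\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\A$ be a conformal net and $\B\subset\A$ any subnet containing the Virasoro subnet. We prove that $\Rep(\B)$ is equivalent, as a balanced $\mathrm W^*$-tensor category, to the category of $\B$-solitons of $\A$ equipped with a unitary half-braiding that is the canonical one on $\Rep(\A)$. No rationality or index hypothesis is needed. When $\B=\A^G$ for a compact group $G$, the $\B$-solitons are the direct integrals of twisted representations, and we obtain $\Rep(\A^G)\cong(\Rep^G(\A))^G$. Mar\'in-Salvador proved this for finite $G$ and predicted it for compact $G$. We also show that every automorphism of a conformal net has a nonzero twisted representation, and that the braiding of $\Rep(\A)$ is always non-degenerate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A conformal net $\A$ describes a chiral conformal field theory by attaching a von Neumann algebra to each arc of the circle. Its representations form a balanced $\mathrm W^*$-tensor category $\Rep(\A)$ \cite{Gui21,MSd}. Outside the rational case this category need not be semisimple or rigid, and there are few tools for computing it. This paper explains how to recover $\Rep(\B)$ from $\A$ for a subnet $\B\subset \A$. We assume neither rationality nor strong additivity, and the index may be infinite.

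\textbf{Fixed-points conformal nets.} The basic example is the net $\A^G$ of fixed points of a group $G$ of automorphisms. Its representations are expected to arise from twisted representations of $\A$ \cite{DVVV}. M\"uger proved this, as a braided equivalence, for rational $\A$ and finite $G$ \cite{Mug05}. Mar\'in-Salvador removed rationality and included the balance.

\begin{theorem*}[{\cite[Thm.~4.19]{MSb}}]
For a finite group $G$ acting faithfully on a conformal net $\A$, the balanced $\mathrm W^*$-tensor category $\Rep(\A^G)$ is equivalent to the $G$-equivariantization of $\bigoplus_{g\in G}\Rep^g(\A)$.
\end{theorem*}

That proof uses the $Q$-system of $\A^G\subset\A$, and so requires finite index. The Outlook of \cite{MSc} predicts an analogue for compact $G$, with direct integrals in place of direct sums. We prove it in Theorem \ref{thm:compact}.

\begin{theorem*}
Let $G$ be a compact group acting faithfully and continuously on a conformal net $\A$. Let $\Rep^G(\A)$ be the category of direct integrals over $g\in G$ of $g$-twisted representations. Taking invariant vectors is an equivalence of balanced $\mathrm W^*$-tensor categories
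\[
(\Rep^G(\A))^G\cong\Rep(\A^G).
\]
\end{theorem*}

Since $\Aut(\A)$ is compact, this covers every fixed-points net. Direct sums suffice only when $G$ is finite (Corollary \ref{cor:twisted}).

\textbf{Conformal subnets.} Many subnets are not fixed points of a group. Call $\B\subset\A$ a \emph{conformal subnet} if it contains the Virasoro subnet. A \emph{$\B$-soliton} is a representation of the pullback of $\A$ to the universal cover of $S^1$ whose restriction to $\B$ is periodic. These form a tensor category $\Sol$ containing $\Rep(\A)$. Our main result is Theorem \ref{thm:main}, of which the theorem above is a special case.

\begin{theorem*}
Let $\B\subset\A$ be any conformal subnet. Let $\Zc$ be the full subcategory of the unitary Drinfeld centre of $\Sol$ whose half-braidings are the canonical ones on $\Rep(\A)$. There is an equivalence of balanced $\mathrm W^*$-tensor categories
\[
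\Zc\cong\Rep(\B).
\]
\end{theorem*}

In particular, the representation category of any conformal subnet of a holomorphic net is a Drinfeld centre. The proof also shows, for every conformal net, that each automorphism has a nonzero twisted representation and that the braiding is non-degenerate (Corollaries \ref{cor:twisted} and \ref{cor:nondeg}). These facts are due to \cite{Mug05} for rational nets and finite groups, and to \cite{KLM} for rational nets, respectively. We do not treat subnets that omit the Virasoro subnet, the involutive structures of \cite[App.~A]{MSb}, or the $\mathrm C^*$-algebraic refinement by continuous tensor categories proposed in \cite{MSc}.

\textbf{Strategy and earlier work.} We first identify representations of $\B$ with solitons carrying a Jones projection. This is a form of $\alpha$-induction \cite{LR95}, which M\"uger used for the same purpose. The main work is to extract a Jones projection from a half-braiding. We construct an absorbing soliton, and use it to prove that charge transporters generate a two-interval algebra and that each half-braiding gives a normal representation of that algebra. The split property then produces the projection.

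For rational nets and finite index, the form of the main theorem is dictated by \cite[Cor.~3.30]{DMNO}; see \cite{GR26} for a physical account. For rational $\B=\A$, generation by charge transporters is due to \cite{KLM}. Our absorbing soliton is the square of a variant of the topological soliton of Longo and Xu \cite{LX04}, and is a relative version of the annulus sector of \cite{BDH}. The idea of computing a Drinfeld centre with an absorbing object comes from Henriques \cite{Hen17}, who treated solitons of a finite index net. The operators $L$ and $R$ are those of \cite{Gui21,MSa}.

\section{Preliminaries}

\subsection{Conformal nets and subnets}

Hilbert spaces are separable, and representations of von Neumann algebras are normal and unital. A \emph{conformal net} $\A$ is an isotonous, local net of von Neumann algebras on a Hilbert space $H_0$, indexed by arcs of $S^1$. It is covariant under a strongly continuous projective representation $U$ of $\mathrm{Diff}^+(S^1)$, and $U(\varphi)$ commutes with the algebra of any arc that $\varphi$ fixes pointwise. The M\"obius group acts with positive energy and has a unique invariant unit vector $\Omega$ up to phase, which is cyclic for the net. We exclude $H_0=\mathbb C$.

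The local algebras are type III factors, and Haag duality, the Reeh--Schlieder theorem and additivity hold \cite{GF93,FJ96}. So does the \emph{split property} \cite{MTW}: if one arc contains the closure of another, a type I factor lies between their algebras. Hence the algebras of two arcs with disjoint closures generate their spatial tensor product.

Let $\J$ be the set of nonempty open intervals of $\R$ of length less than $1$. For $I\in \J$, write $\A(I)$ for the algebra of the arc $e^{2\pi iI}$. For $I=(a,b)$ put
\[
I^+=(b,a+1),\qquad I^-=(b-1,a).
\]
Then $\A(I^\pm)=\A(I)'$, and $J\subset I^+$ if and only if $I\subset J^-$. We write $I\Subset J$ for $\overline I\subset J$. If $J\Subset I^+$, some $O\in\J$ contains $I\cup J$. We use three elementary facts.
\begin{enumerate}
\item[(F1)] Any two intervals are joined by a chain of inclusions. So an object depending on $I\in\J$ and unchanged by inclusions is independent of $I$.
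\item[(F2)] Hilbert spaces $X_I$ with functorial unitaries $X_I\to X_J$ for $I\subset J$ form a local system on $\R$. So they are canonically identified with a single Hilbert space.
\item[(F3)] If $F$ is a type I subfactor of a von Neumann algebra $N$, then $N=F\bar\otimes(F'\cap N)$. Commuting representations of $F$ and $F'\cap N$ combine to one of $N$. If $N_0\subset F'\cap N$ and $F\vee N_0=N$, then $N_0=F'\cap N$.
\end{enumerate}

\begin{definition}
A \emph{conformal subnet} $\B\subset\A$ is an isotonous, $U$-covariant family of von Neumann subalgebras $\B(I)\subset\A(I)$ such that $U(\varphi)\in\B(I)$ whenever $\varphi$ is supported in the arc of $I$.
\end{definition}

Fix such a subnet, and let $e$ be the projection onto $\overline{\B(I)\Omega}$, which is independent of $I$. Then $\B$ acts faithfully on $eH_0$ as a conformal net. By Takesaki's theorem there are compatible normal conditional expectations $E:\A(I)\to\B(I)$ with $exe=E(x)e$. Thus $\A(I)\cap\{e\}'=\B(I)$, and we set
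\[
\D(I):=\A(I)\vee\{e\}=\B(I^+)'.
\]
For $I\subset J$, diffeomorphisms supported in $J$ move $I$ over any $K\Subset J$. By additivity,
\begin{equation}\label{eq:relative}
\A(J)=\A(I)\vee\B(J).
\end{equation}

\subsection{Solitons and Connes fusion}

A \emph{representation of $\A_\R$} is a Hilbert space $X$ with representations $\pi_I$ of $\A(I)$, for $I\in\J$, compatible with inclusions in $\J$. A bounded map is \emph{$I$-linear} if it intertwines $\pi_I$, and is a morphism if it is $I$-linear for all $I$. By additivity, $\pi_I$ commutes with $\pi_{I^\pm}$.

\begin{definition}
Such an $X$ is a \emph{$\B$-soliton} if $\pi_{I+1}=\pi_I$ on $\B(I)$ for all $I$. We write $\Sol$ for the $\mathrm W^*$-category of $\B$-solitons. For $g\in\Aut(\A)$, we call $X$ \emph{$g$-twisted} if $\pi_{I+1}=\pi_I\circ g$ for all $I$.
\end{definition}

The $\A$-solitons form $\Rep(\A)$. The definition of twisted representations is that of \cite[Sec.~2.1]{MSb}. We now extend Connes fusion to all representations of $\A_\R$, omitting the trivial case of zero objects throughout.

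Let $X_\pm(I)$ be the space of $I^\pm$-linear maps $H_0\to X$. It increases with $I$. Since $\A(I^\pm)$ has type III, it contains a unitary $w$, and $X_\pm(I)=w\A(I)$ by Haag duality. Let $X\boxtimes_IY$ be the separated completion of $X_+(I)\otimes Y$ for the form
\[
\langle\xi\otimes\chi,\xi'\otimes\chi'\rangle=\langle\pi_I(\xi'^*\xi)\chi,\chi'\rangle .
\]
For a unitary $w\in X_+(I)$, the map $\chi\mapsto w\otimes\chi$ is a unitary from $Y$ onto $X\boxtimes_IY$. So inclusions of intervals induce unitaries, and (F2) yields a single space $X\boxtimes Y$. The operators $L_I(\xi):Y\to X\boxtimes Y$, $\chi\mapsto\xi\otimes\chi$, are unchanged when $I$ is enlarged, are unitary for unitary $\xi$, and satisfy
\begin{equation}\label{eq:L}
L_I(\xi')^*L_I(\xi)=\pi_I(\xi'^*\xi),\qquad L_I(\xi x)=L_I(\xi)\pi_I(x)\quad(x\in\A(I)).
\end{equation}
For $v\in\pi^X_{I^+}(\A(I^+))'$, put $\kappa_I(v)=L_I(w)\pi_I(w^*vw)L_I(w)^*$. This is a faithful representation, compatible with inclusions, and characterized by
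\begin{equation}\label{eq:kappa}
\kappa_I(v)L_I(\xi)=L_I(v\xi).
\end{equation}
We let $\A(I)$ act on $X\boxtimes Y$ by $\pi_I=\kappa_I\circ\pi_I^X$. If $J\Subset I^+$, $O\supset I\cup J$ and $y\in\A(J)$, then
\[
\pi_J(y)L_I(\xi)=L_O(\pi_J(y)\xi)=L_O(\xi y)=L_I(\xi)\pi_J(y).
\]
By additivity $L_I(\xi)$ is $I^+$-linear, and so $\kappa_I$ commutes with $\pi_{I^+}$.

On morphisms, set $(f\boxtimes f')L_I(\xi)=L_I(f\xi)f'$. The unitors are given by $L_I(\xi)=\xi$ on $H_0$ and by $L_I(x)=\pi_I(x)$ for $x\in (H_0)_+(I)=\A(I)$. The associator is the identification
\begin{equation}\label{eq:assoc}
L_I(L_I(\xi)\eta)=L_I(\xi)L_I(\eta),\qquad \xi\in X_+(I),\ \eta\in Y_+(I).
\end{equation}
It is unitary by \eqref{eq:L} and \eqref{eq:kappa}. It is $I$-linear and independent of $I$, hence a morphism. The pentagon and triangle axioms are immediate on vectors of the form $L_I(\xi)L_I(\eta)L_I(\zeta)\chi$. We obtain a $\mathrm W^*$-tensor category, and we suppress its associators and unitors.

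For $\eta\in Y_-(J)$, define $R_J(\eta)=L_{J^-}(w)\eta w^*:X\to X\boxtimes Y$, where $w\in X_+(J^-)$ is unitary. By \eqref{eq:L},
\begin{equation}\label{eq:LR}
R_J(\eta)\xi=L_I(\xi)\eta\qquad(J\subset I^+,\ \xi\in X_+(I)),
\end{equation}
and this determines $R_J(\eta)$. It follows that $R_J(\eta)$ is natural, $J^-$-linear, unchanged when $J$ is enlarged, and unitary for unitary $\eta$. For $x\in\A(J)$,
\begin{equation}\label{eq:R}
\begin{gathered}
R_J(\eta')^*R_J(\eta)=\pi_J(\eta'^*\eta),\qquad R_J(\eta x)=R_J(\eta)\pi_J(x),\\
\pi_J(x)R_J(\eta)=R_J(\pi_J(x)\eta).
\end{gathered}
\end{equation}
Composing with a unitary $I^+$-linear map out of $H_0$, and using \eqref{eq:assoc} and \eqref{eq:LR}, gives
\begin{equation}\label{eq:locality}
L_I(\xi)R_J(\eta)=R_J(\eta)L_I(\xi)\quad(J\subset I^+),\qquad R_J(R_J(\eta)\eta')=R_J(\eta)R_J(\eta').
\end{equation}

If $Y\in\Rep(\A)$, then $Y_+(I)=Y_-(I)$. For any $X$, the formula
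\begin{equation}\label{eq:beta}
\beta_{Y,X}L_I(\eta)=R_I(\eta)
\end{equation}
then defines a unitary morphism $\beta_{Y,X}:Y\boxtimes X\to X\boxtimes Y$. On twisted representations, $\boxtimes$ is the Connes fusion of \cite{MSa,MSb}, with our $\xi$ corresponding to the bounded vector $\xi\Omega$. On $\Rep(\A)$, $\beta$ is the braiding used there.

Every representation of a conformal net carries a canonical representation of the universal cover of the M\"obius group, preserved by morphisms \cite{DFK}. In it, a small rotation acts, up to a phase, by $\prod_k\pi(U(\varphi_k))$, for a factorization of the rotation into diffeomorphisms $\varphi_k$ close to the identity and supported in short arcs. With $L_0$ the generator of rotations, $\vartheta=e^{-2\pi iL_0}$ is a balance \cite{MSd}. We apply this to $\B$-solitons by restricting them to $\B$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
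\item Let $X,Y$ be representations of $\A_\R$ and $x,y,z\in\A(I)$. If $\pi^X_I(x)=\pi^X_{I+1}(y)$ and $\pi^Y_I(y)=\pi^Y_{I+1}(z)$, then $\pi_I(x)=\pi_{I+1}(z)$ on $X\boxtimes Y$. In particular, $\Sol$ is closed under $\boxtimes$.
\item A map between $\B$-solitons that is $O$-linear and $I^+$-linear for some $I\Subset O$ is a morphism.
\item On a $\B$-soliton, $e^{-2\pi iL_0}\pi_I(x)=\pi_{I-1}(x)e^{-2\pi iL_0}$ for all $x\in\A(I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $J\Subset I^+$, $O\supset I\cup J$ and a unitary $w\in X_+(J)$. Since $I+1\subset J^+$,
\[
\pi_I(x)L_J(w)=L_O(\pi_{I+1}(y)w)=L_O(wy)=L_J(w)\pi_{I+1}(z)=\pi_{I+1}(z)L_J(w).
\]

(2) The arcs of $O$ and $I^+$ cover the circle, so the map intertwines $\B$ by additivity. Now apply \eqref{eq:relative} and (F1).

(3) Let $\varphi$ be supported in a short arc, and lift it to $\R$ so that it has fixed points. A short interval $I$ lies in a common $O\in\J$ with some lift of that arc, and $\pi(U(\varphi))=\pi_O(U(\varphi))$ by periodicity. Hence $\Ad\pi(U(\varphi))\circ\pi_I=\pi_{\varphi I}\circ\Ad U(\varphi)$. By additivity this holds for all $I$. Write the translation by $-1$ as a product of such lifts.
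\end{proof}

\section{Jones projections on solitons}

\begin{definition}
A \emph{Jones projection} on $X\in\Sol$ is a projection $p\in B(X)$ such that, for all $I\in\J$,
\begin{enumerate}
\item[(J1)] $p\pi_I(x)p=\pi_I(E(x))p$ for $x\in\A(I)$;
\item[(J2)] $\pi_I(\A(I))pX$ is total in $X$.
\end{enumerate}
The pairs $(X,p)$, with the soliton morphisms that intertwine the projections, form a $\mathrm W^*$-category $\Jon$.
\end{definition}

For example, $e$ is a Jones projection on $H_0$. By (J1), $p$ commutes with $\B$, so $pX\in\Rep(\B)$.

\begin{proposition}\label{prop:descent}
\begin{enumerate}
\item For $(X_i,p_i)\in\Jon$, every bounded $\B(I)$-linear map $t:p_1X_1\to p_2X_2$ has a unique $I$-linear extension $\hat t:X_1\to X_2$. It satisfies $\hat tp_1=p_2\hat t$, and $t\mapsto\hat t$ preserves products and adjoints.
\item Jones projections on $X$ correspond bijectively, by $p=\Pi_I(e)$, to families of representations $\Pi_I$ of $\D(I)$ that extend $\pi_I$ and are compatible with inclusions. If $t:eH_0\to pX$ is a $\B(I)$-linear unitary, then $\Pi_I=\Ad\hat t$.
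\item The functor $(X,p)\mapsto pX$ is an equivalence $\Jon\to\Rep(\B)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) For $\chi,\chi'\in pX$, (J1) gives
\begin{equation}\label{eq:inner}
\langle\pi_I(x)\chi,\pi_I(y)\chi'\rangle=\langle\pi_I(E(y^*x))\chi,\chi'\rangle .
\end{equation}
A matrix $(E(x_j^*x_i))$ is positive, and $t$ intertwines the actions of its square root. Hence $\sum\pi_I(x_i)\chi_i\mapsto\sum\pi_I(x_i)t\chi_i$ is well defined and has norm at most $\|t\|$. The other assertions follow from (J1), (J2) and \eqref{eq:inner}.

(2) Given $p$, a unitary $t$ as stated exists because $\B(I)$ has type III. By (1), $\Ad\hat t$ extends $\pi_I$ and sends $e$ to $p$. These two properties determine it, which gives compatibility. Conversely, given the $\Pi_I$, the projection $\Pi_I(e)$ is independent of $I$ and satisfies (J1). It satisfies (J2) because, by Reeh--Schlieder, the projections $ueu^*$ with $u\in\A(I)$ unitary have supremum $1$.

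(3) If $t$ is a morphism of $\B$-representations, uniqueness in (1) and (F1) show that $\hat t$ is independent of $I$. So the functor is fully faithful.

Let $H\in\Rep(\B)$. Let $X_I$ be the separated completion of $\A(I)\otimes H$ for the form on the right of \eqref{eq:inner}, with $\A(I)$ acting by left multiplication. For $I\subset J$, the natural map $X_I\to X_J$ is an isometry. A $\B(J)$-linear unitary $H\cong eH_0$ identifies $X_J$ with $H_0$, and the image of $X_I$ with the closed span of $\A(I)eH_0$, which is $H_0$. Thus (F2) gives a representation $X$ of $\A_\R$. It contains $H=1\otimes H$, and the projection onto $H$ satisfies (J1) and (J2).

For $b\in\B(I)$, the operators $\pi_I(b)$ and $\pi_{I+1}(b)$ agree on $H$ and commute with $\pi_{I^+}$. By (J2) they are equal, so $X\in\Sol$.
\end{proof}

\section{The category of representations of a conformal subnet}

\begin{definition}
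A \emph{half-braiding} on $X\in\Sol$ is a family of unitary morphisms $c_Y:Y\boxtimes X\to X\boxtimes Y$, natural in $Y\in\Sol$, with
\[
c_{Y_1\boxtimes Y_2}=(c_{Y_1}\boxtimes1)(1\boxtimes c_{Y_2}).
\]
It is \emph{normalized} if $c_Y=\beta_{Y,X}$ for all $Y\in\Rep(\A)$. We write $\Zc$ for the category of solitons with a normalized half-braiding. Its morphisms are the soliton morphisms that commute with the half-braidings.
\end{definition}

\subsection{From Jones projections to half-braidings}

Let $Y\in\Sol$, $\eta\in Y_+(I)$ and $\eta'\in Y_-(I)$. Then $\eta'^*\eta$ commutes with $\B(I^+)$, so it lies in $\D(I)$.

\begin{lemma}\label{lem:half}
For $(X,p)\in\Jon$, there is a unique normalized half-braiding on $X$ such that, for all $Y,I,\eta,\eta'$ as above,
\begin{equation}\label{eq:half}
R_I(\eta')^*c_YL_I(\eta)=\Pi_I(\eta'^*\eta).
\end{equation}
\end{lemma}

\begin{proof}
Choose unitaries $w\in Y_+(I)$ and $w'\in Y_-(I)$, and put $c_Y=R_I(w')\Pi_I(w'^*w)L_I(w)^*$. By \eqref{eq:L} and \eqref{eq:R}, this unitary satisfies \eqref{eq:half}, which determines it. So it is independent of $w$, $w'$ and $I$.

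Replacing $(w,w')$ by $(\pi_I(x)w,\pi_I(x)w')$, with $x\in\A(I)$ unitary, shows that $c_Y$ is $I$-linear. Naturality follows from \eqref{eq:half} and $\eta'^*(f\eta)=(f^*\eta')^*\eta$. Taking $w'=w$ for $Y\in\Rep(\A)$ gives the normalization.

Now take $J\Subset I^+$, $O\supset I\cup J$, and unitaries $w_i\in(Y_i)_+(I)$ and $w_i'\in(Y_i)_-(J)$. Put $v_i=w_i'^*w_i$, $w=L_I(w_1)w_2$ and $w'=R_J(w_2')w_1'$. By \eqref{eq:LR}, $w'^*w=v_1v_2$. By \eqref{eq:assoc} and \eqref{eq:locality},
\begin{align*}
(c_{Y_1}\boxtimes1)(1\boxtimes c_{Y_2})L_I(w)&=(c_{Y_1}\boxtimes1)L_I(w_1)R_J(w_2')\Pi_O(v_2)\\
&=R_J(w_2')R_J(w_1')\Pi_O(v_1v_2)=c_{Y_1\boxtimes Y_2}L_I(w).\qedhere
\end{align*}
\end{proof}

\subsection{Charge transporters and an absorbing soliton}

Let $J\Subset I^+$. The gap between $I$ and $J$ is $I^+\cap J^-$, and the gap between $J$ and $I+1$ is $I^+\cap J^+$. Define
\[
\M(I,J):=\big(\A(I^+\cap J^-)\vee\B(I^+\cap J^+)\big)'.
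\]
An \emph{$(I,J)$-transporter} is an operator $w'^*w$, where $Y\in\Sol$ and $w\in Y_+(I)$, $w'\in Y_-(J)$ are unitary. Every such operator lies in $\M(I,J)$.

Let $h$ be an increasing diffeomorphism of $\R$ with $h(t+2)=h(t)+1$. For $K\in\J$, define $h_K=\Ad U(\varphi):\A(K)\to\A(hK)$, where $\varphi$ is a circle diffeomorphism with a lift that agrees with $h$ on $K$. This map is independent of $\varphi$ and sends $\B(K)$ onto $\B(hK)$. Moreover $h_{K+2}=h_K$.

\begin{lemma}\label{lem:annulus}
There exist a nonzero $Q\in\Sol$ and faithful representations $\kappa_K$ of $\M(hK,h(K+1))$ on $Q$, for $K\in\J$, with the following properties. They are compatible with inclusions, $\kappa_K$ commutes with $\pi_{K^+}$, and $\kappa_K\circ h_K=\pi_K$.
\end{lemma}

\begin{proof}
The arcs of $hK$ and $h(K+1)$ have disjoint closures. By the split property,
\begin{equation}\label{eq:tau}
\tau_K(x\otimes b)=h_K(x)\,h_{K+1}(b)
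\end{equation}
defines a representation $\tau$ of $(\A\otimes\B)_\R$ on $H_0$. Let $Q=\tau\boxtimes\tau$, the fusion being taken for the conformal net $\A\otimes\B$, and restrict it to $\A\otimes1$. For $b\in\B(K)$,
\[
\tau_K(b\otimes1)=\tau_{K+1}(1\otimes b),\qquad\tau_K(1\otimes b)=\tau_{K+1}(b\otimes1).
\]
So $Q$ is a $\B$-soliton by Lemma \ref{lem:basic}(1). The image of $\tau_{K^+}$ is $\A(h(K^+))\vee\B(h(K^++1))$, whose commutant is $\M(hK,h(K+1))$. The representations \eqref{eq:kappa} therefore have the stated properties.
\end{proof}

\begin{proposition}\label{prop:generation}
The $(I,J)$-transporters generate $\M(I,J)$ as a von Neumann algebra.
\end{proposition}

\begin{proof}
Let $t\in B(H_0)$ commute with all $(I,J)$-transporters. Taking $Y=H_0$ shows that $t\in\A(I^+)\cap\A(J^-)$. For every $Y\in\Sol$, with $w,w'$ as above,
\[
\pi^Y_{I^+}(t)=wtw^*=w'tw'^*=\pi^Y_{J^-}(t).
\]
Fix $Z\Subset J$. Choose $h$ equal to the identity on $J^-$ and such that $h(I+1)=Z$. Lemma \ref{lem:annulus} gives
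\[
\kappa_{J^-}(t)=\pi^Q_{J^-}(t)=\pi^Q_{I^+}(t).
\]
The right side commutes with $\kappa_I(\M(I,Z))=\kappa_{J^-}(\M(I,Z))$. Since $\kappa_{J^-}$ is faithful,
\[
t\in\M(I,Z)'=\A(I^+\cap Z^-)\vee\B(I^+\cap Z^+).
\]
Let $Z$ increase to $J$. By the split property, these decreasing algebras can be identified simultaneously with $\A(I^+\cap Z^-)\bar\otimes\B(I^+\cap Z^+)$ acting on $H_0\otimes eH_0$. Take commutants there, and apply Haag duality and additivity in each tensor factor. This shows that their intersection is $\M(I,J)'$. Hence $t\in\M(I,J)'$.
\end{proof}

\begin{lemma}\label{lem:absorbing}
Given $J\Subset I^+$, one can choose $h$ in Lemma \ref{lem:annulus} so that $\kappa_I$ is defined on $\M(I,J)$ and the following holds. For each $Y\in\Sol$ and each unitary $w'\in Y_-(J)$, there is a unitary morphism $m:Y\boxtimes Q\to Q$ with
\[
mL_I(\eta)=\kappa_I(w'^*\eta)\qquad(\eta\in Y_+(I)).
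\]
\end{lemma}

\begin{proof}
Choose $O\Supset I$ with $J\Subset O^+$. Choose $h$ equal to the identity on $O$ and such that $h(I+1)=J$. Then $\kappa_O=\pi_O$ on $\A(O)$.

For a unitary $w\in Y_+(I)$, put $m=\kappa_I(w'^*w)L_I(w)^*$. This is an $I^+$-linear unitary, and it satisfies the displayed formula by \eqref{eq:L}. Let $x\in\A(O)$ and $y=w^*\pi_O(x)w\in\A(O)$. Since $O\subset J^-$, we have $w'^*wy=xw'^*w$. Therefore
\[
m\pi_O(x)L_I(w)=mL_I(w)\pi_O(y)=\kappa_O(w'^*wy)=\pi_O(x)mL_I(w).
\]
So $m$ is $O$-linear, and it is a morphism by Lemma \ref{lem:basic}(2).
\end{proof}

\subsection{From half-braidings to Jones projections}

\begin{lemma}\label{lem:normal}
Let $c$ be a half-braiding on $X\in\Sol$, and let $J\Subset I^+$. There is a unique representation $T_{I,J}$ of $\M(I,J)$ on $X$ such that
\[
T_{I,J}(w'^*w)=R_J(w')^*c_YL_I(w)
\]
for all $Y\in\Sol$ and all unitaries $w\in Y_+(I)$, $w'\in Y_-(J)$. It commutes with $\pi_{I^+\cap J^-}$.
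\end{lemma}

\begin{proof}
Uniqueness follows from Proposition \ref{prop:generation}. Take $Q$ and $\kappa=\kappa_I$ from Lemma \ref{lem:absorbing}. By \eqref{eq:kappa}, $\M(I,J)$ acts on $Q\boxtimes X$ by $\tilde\kappa(v)L_I(\zeta)=L_I(\kappa(v)\zeta)$. Fix a unitary $s\in X_+(I)$, and define a representation of $\M(I,J)$ on $Q$ by
\[
\Theta(v)=L_I(s)^*c_Q\,\tilde\kappa(v)\,c_Q^*L_I(s).
\]

Let $v=w'^*w$ be a transporter, and let $m$ be the morphism associated with $w'$. Then $\kappa(v)=mL_I(w)$, so $\tilde\kappa(v)=(m\boxtimes1_X)L_I(w)$ by \eqref{eq:assoc}. Naturality and multiplicativity of $c$ give
\[
c_Q\tilde\kappa(v)c_Q^*=(1_X\boxtimes m)\,c_{Y\boxtimes Q}\,L_I(w)c_Q^*=(1_X\boxtimes m)(c_Y\boxtimes1_Q)L_I(w).
\]
The operator $w_1=L_I(s)^*c_YL_I(w)s$ is a unitary in $Y_+(I)$. By \eqref{eq:assoc},
\[
(c_Y\boxtimes1_Q)L_I(w)L_I(s)=L_I(s)L_I(w_1).
\]
Hence $\Theta(v)=mL_I(w_1)=\kappa(w'^*w_1)$. By \eqref{eq:LR},
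\[
w'^*w_1=s^*R_J(w')^*c_YL_I(w)s.
\]

Thus $\Theta$ maps transporters into $\kappa(\M(I,J))$. By Proposition \ref{prop:generation}, it maps all of $\M(I,J)$ there. The representation $T_{I,J}=\Ad s\circ\kappa^{-1}\circ\Theta$ has the required values. Its image lies in $s\M(I,J)s^*$, which commutes with $\pi_{I^+\cap J^-}$ because $s$ is $I^+$-linear.
\end{proof}

\begin{proposition}\label{prop:iso}
The construction of Lemma \ref{lem:half} is an isomorphism of categories $\Jon\to\Zc$.
\end{proposition}

\begin{proof}
Let $(X,c)\in\Zc$ and $O\in\J$. Choose $K\Subset\tilde K\Subset O$ and a type I factor $F$ with $\A(K)\subset F\subset\A(\tilde K)$. Let $I,J$ be the left and right components of $O\setminus\overline K$, and define $\tilde I,\tilde J$ in the same way from $\tilde K$. Then
\[
\M(I,J)=\A(K)'\cap\D(O),\qquad\tilde\M:=\M(\tilde I,\tilde J)=\A(\tilde K)'\cap\D(O).
\]
We record two properties of $T=T_{I,J}$.

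First, $T=T_{\tilde I,\tilde J}$ on $\tilde\M$, since the two agree on transporters. So $T(\tilde\M)$ commutes with $\pi_O(F)$.

Second, $T=\pi_O$ on $\A(K)'\cap\A(O)$. Indeed, by Proposition \ref{prop:generation} for the subnet $\A\subset\A$, this algebra is generated by transporters with $Y\in\Rep(\A)$. For these, the normalization gives
\[
T(w'^*w)=R_O(w')^*R_O(w)=\pi_O(w'^*w).
\]

By the split property,
\[
(\A(O)\vee\tilde\M)'=\A(O^+)\cap\big(\A(\tilde K)\vee\B(O^+)\big)=\B(O^+).
\]
Thus $\D(O)=\A(O)\vee\tilde\M$. By (F3), $F'\cap\D(O)$ is generated by $F'\cap\A(O)$ and $\tilde\M$. It is contained in $\M(I,J)$, and the two properties show that its image under $T$ commutes with $\pi_O(F)$. By (F3) again, $\pi_O|_F$ and $T|_{F'\cap\D(O)}$ combine to a representation $\Pi_O$ of $\D(O)$. It extends both $\pi_O$ and $T|_{\tilde\M}$.

So \eqref{eq:half} holds on $O$ for unitaries $w\in Y_+(\tilde I)$ and $w'\in Y_-(\tilde J)$. Since $Y_+(O)=w\A(O)$ and $Y_-(O)=w'\A(O)$, it holds for all $\eta$ and $\eta'$.

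We have also shown that the operators $\eta'^*\eta$, with $\eta\in Y_+(O)$ and $\eta'\in Y_-(O)$ unitary, generate $\D(O)$. Hence \eqref{eq:half} determines $\Pi_O$, and the $\Pi_O$ are compatible with inclusions. By Proposition \ref{prop:descent}(2), $c$ comes from a unique Jones projection.

Finally, by \eqref{eq:half}, a soliton morphism commutes with the half-braidings if and only if it intertwines these generating unitaries. This happens if and only if it intertwines the $\Pi_O$, that is, the Jones projections.
\end{proof}

\subsection{The equivalence of balanced $\mathrm W^*$-tensor categories}

In the Drinfeld centre, the tensor product of $(X_1,c^1)$ and $(X_2,c^2)$ carries the half-braiding $(1\boxtimes c^2_Y)(c^1_Y\boxtimes1)$. The braiding $X_2\boxtimes X_1\to X_1\boxtimes X_2$ is $c^1_{X_2}$.

Let $(X,c)\in\Zc$ have Jones projection $p$. By \eqref{eq:inner}, periodicity and (J2), there is a unitary $u_X$ on $X$, independent of $I$, with
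\[
u_X\pi_I(x)\chi=\pi_{I+1}(x)\chi\qquad(x\in\A(I),\ \chi\in pX).
\]
Put $\theta_X=u_Xe^{-2\pi iL_0}$.

\begin{theorem}\label{thm:main}
Let $\B$ be a conformal subnet of a conformal net $\A$. Then $\Zc$ is a braided $\mathrm W^*$-tensor subcategory of the Drinfeld centre of $\Sol$, and $\theta$ is a balance on it. The functor
\[
\mathfrak R:\Zc\to\Rep(\B),\qquad(X,c)\mapsto pX,
\]
is an equivalence of balanced $\mathrm W^*$-tensor categories.
\end{theorem}

\begin{proof}
By Propositions \ref{prop:descent} and \ref{prop:iso}, $\mathfrak R$ is an equivalence of $\mathrm W^*$-categories. The unit of the centre corresponds to $(H_0,e)$, by \eqref{eq:half}.

Let $(X_i,c^i)\in\Zc$ and $H_i=p_iX_i$. Denote fusion for $\B$ by $\boxtimes^\B$, and its operators by $L^\B$. For $t\in(H_1)_+(I)$, Proposition \ref{prop:descent}(1) gives $\hat t\in(X_1)_+(I)$. Take $t$ unitary and $s=\hat t$, so that $\Pi^1_{I^+}=\Ad s$.

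Let $J\Subset I^+$, $Y\in\Sol$ and $\eta\in Y_+(J)$, and let $w'\in Y_-(J)$ be unitary. By \eqref{eq:half} and \eqref{eq:LR},
\begin{equation}\label{eq:flat}
c^1_YL_J(\eta)s=R_J(w')\,s\,w'^*\eta=L_I(s)\eta.
\end{equation}
By \eqref{eq:assoc} on an interval containing $I\cup J$, this gives $(c^1_Y\boxtimes1)L_J(\eta)L_I(s)=L_I(s)L_J(\eta)$. Using \eqref{eq:locality}, we see that the product half-braiding $c$ satisfies
\[
R_J(w')^*c_YL_J(\eta)=L_I(s)\Pi^2_J(w'^*\eta)L_I(s)^*.
\]
Taking $Y\in\Rep(\A)$ and $\eta=w'$ shows that $c$ is normalized. So $\Zc$ is closed under tensor products, and on $X_1\boxtimes X_2$ we have
\begin{equation}\label{eq:product}
\Pi_J=\Ad L_I(s)\circ\Pi^2_J,\qquad p=L_I(s)p_2L_I(s)^*.
\end{equation}

Define
\[
\Phi:H_1\boxtimes^\B H_2\to p(X_1\boxtimes X_2),\qquad L^\B_I(t)\chi\mapsto L_I(\hat t)\chi.
\]
For $t,t'\in(H_1)_+(I)$, the operator $\hat t'^*\hat t$ lies in $\A(I)\cap\{e\}'=\B(I)$ and restricts to $t'^*t$. So $\Phi$ is isometric, and by \eqref{eq:product} it has the stated range. By uniqueness of extensions, it is natural, independent of $I$, and $\B(I)$-linear.

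For $t_i\in(H_i)_+(I)$, the extension of $\Phi L^\B_I(t_1)t_2$ is $L_I(\hat t_1)\hat t_2$. Hence both sides of the associativity condition for $\Phi$ send $L^\B_I(t_1)L^\B_I(t_2)\chi$ to $L_I(\hat t_1)L_I(\hat t_2)\chi$. The unit conditions are immediate. Thus $(\mathfrak R,\Phi)$ is a tensor equivalence.

Let $t_1\in(H_1)_+(I)$ and $t_2\in(H_2)_+(J)$ be unitary. By \eqref{eq:beta} and \eqref{eq:LR}, the braiding of $\Rep(\B)$ sends $L^\B_J(t_2)t_1$ to $L^\B_I(t_1)t_2$. By \eqref{eq:flat}, $c^1_{X_2}$ sends $L_J(\hat t_2)\hat t_1$ to $L_I(\hat t_1)\hat t_2$. So the equivalence is braided.

Finally, for $\chi\in pX$, Lemma \ref{lem:basic}(3) gives
\[
\theta_X\pi_I(x)\chi=u_X\pi_{I-1}(x)\vartheta_{pX}\chi=\pi_I(x)\vartheta_{pX}\chi.
\]
Thus $\theta_X$ is the morphism of $\Zc$ that $\mathfrak R$ sends to $\vartheta_{pX}$. It follows that $\theta$ is a balance and that $\mathfrak R$ preserves it.
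\end{proof}

\begin{corollary}
If every representation of $\A$ is a multiple of $H_0$, then $\Rep(\B)$ is equivalent to the whole unitary Drinfeld centre of $\Sol$.
\end{corollary}

\begin{proof}
Every half-braiding has $c_{H_0}=1$, so it is normalized by naturality.
\end{proof}

\begin{corollary}\label{cor:nondeg}
Let $\A$ be any conformal net. If $X\in\Rep(\A)$ satisfies $\beta_{X,Y}\beta_{Y,X}=1$ for all $Y\in\Rep(\A)$, then $X$ is a multiple of $H_0$.
\end{corollary}

\begin{proof}
By \eqref{eq:LR} and \eqref{eq:beta}, $\beta_{X,Y}\beta_{Y,X}L_{I+1}(\eta)=L_I(\eta)$ on $X$. So the hypothesis says that $L_{I+1}(\eta)=L_I(\eta)$ on $X$. Use the notation of the proof of Proposition \ref{prop:iso}, with $\B=\A$. For an $(I,J)$-transporter,
\[
\pi_O(w'^*w)=L_J(w')^*L_I(w)=L_J(w')^*L_{I+1}(w)=\pi_{K^+}(w'^*w).
\]
By Proposition \ref{prop:generation}, $\pi_O=\pi_{K^+}$ on $F'\cap\A(O)$. By (F3), this algebra and $\A(O^+)$ generate $F'\subset\A(K^+)$. Hence $\pi_{K^+}(F')$ commutes with $\pi_O(F)$.

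The two combine to a representation of $B(H_0)$ that agrees with $\pi$ on $\A(O)$ and on $\A(\tilde K^+)$. These arcs cover the circle, so it agrees with $\pi$ on every local algebra. A normal representation of $B(H_0)$ is a multiple of $H_0$.
\end{proof}

\section{The category of representations of the fixed-points conformal net}

The group $\Aut(\A)$ consists of the unitaries of $H_0$ that fix $\Omega$ and normalize each $\A(I)$. By the split property it is compact and metrizable in the strong topology \cite{DL84}. Since $\A^G=\A^{\overline G}$, we fix a closed subgroup $G$. We write $V_g$ for its unitaries and $gx=V_gxV_g^*$.

The $V_g$ commute with $U$ \cite{Wei05}, so $\B=\A^G$ is a conformal subnet. Here $e=\int_GV_g\,dg$ and $E(x)=\int_Ggx\,dg$.

The Virasoro subnet has trivial relative commutant in $\A(I)$ \cite{Car04}. So $G$ acts minimally on $\A(I)$, with type III fixed-point algebra. For such an action, every finite-dimensional unitary representation $\sigma$ of $G$ has a \emph{multiplet} \cite{ILP,Yam99}, that is, elements $\psi_i\in\A(I)$ with
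\[
\psi_i^*\psi_j=\delta_{ij},\qquad\sum_i\psi_i\psi_i^*=1,\qquad g\psi_i=\sum_j\sigma_{ji}(g)\psi_j.
\]
If $x_i\in\A(I)$ transform in the same way, then $x_i=b\psi_i$ with $b=\sum_jx_j\psi_j^*\in\B(I)$. Call an element \emph{$G$-finite} if its orbit spans a finite-dimensional space. The $G$-finite elements of $\A(I)$ are $\sigma$-weakly dense, and they are spanned by the elements $b\psi_i$.

\subsection{Direct integrals of twisted representations}

Let $\Rep^G(\A)$ be the category of representations of $\A_\R$ unitarily equivalent to $\int_G^\oplus X_g\,d\mu(g)$, where $\mu$ is a Borel probability measure and $X_g$ is a measurable field of $g$-twisted representations. Write $P$ for the diagonal spectral measure and $\lambda(f)=\int f\,dP$. Integrals of $G$-finite expressions against $P$ are finite sums. For example, if $gx=\sum_kf_k(g)x_k$, then
\begin{equation}\label{eq:monodromy}
\pi_{I+1}(x)=\int_G\pi_I(gx)\,dP(g):=\sum_k\pi_I(x_k)\lambda(f_k).
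\end{equation}

\begin{proposition}\label{prop:integral}
We have $\Rep^G(\A)=\operatorname{Sol}_{\A^G}(\A)$. The spectral measure $P_X$ is determined by $X$ and is intertwined by all morphisms. Moreover, $P_{X\boxtimes Y}$ is the image of $P_X\boxtimes P_Y$ under multiplication $G\times G\to G$.
\end{proposition}

\begin{proof}
A direct integral of twisted representations is clearly a $\B$-soliton. Conversely, let $X$ be a $\B$-soliton. For a multiplet $\psi$ of $\sigma$ in $\A(I)$, define the unitary matrix
\[
u^\sigma_{ji}=\pi_I(\psi_j)^*\pi_{I+1}(\psi_i).
\]
Two multiplets differ by a unitary of $\B(I)$, so $u^\sigma$ is independent of $\psi$. By (F1), it is independent of $I$. Its entries commute with $\pi_{I^+}$, and $I$ is arbitrary. They therefore lie in the centre of the von Neumann algebra generated by all the $\pi_I$.

An intertwiner $t:\sigma\to\rho$, with $\phi$ a multiplet of $\rho$, gives an element $\sum t_{ki}\phi_k\psi_i^*$ of $\B(I)$. Periodicity of this element yields $u^\rho t=tu^\sigma$. The products $\psi_i\phi_k$ form a multiplet of $\sigma\otimes\rho$, so centrality gives $u^{\sigma\otimes\rho}_{jl,ik}=u^\sigma_{ji}u^\rho_{lk}$.

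By Tannaka duality, each character of the commutative $\mathrm C^*$-algebra generated by these entries sends every $u^\sigma$ to $\sigma(g)$, for a unique $g\in G$. This $g$ depends continuously on the character. We obtain a central $*$-homomorphism $\lambda:C(G)\to B(X)$ with $\lambda(\sigma_{ji})=u^\sigma_{ji}$, and hence a spectral measure $P$. Equation \eqref{eq:monodromy} holds for the elements $b\psi_i$, hence for all $G$-finite elements. Conversely, \eqref{eq:monodromy} forces $\lambda(\sigma_{ji})=u^\sigma_{ji}$. So $P$ is unique and is intertwined by morphisms.

Disintegrate $X=\int^\oplus X_g\,d\mu(g)$ with respect to $P$. We obtain normal fibres from the split property, as in \cite{KLM}. For each $I$ with rational endpoints, choose $O\Supset I$ and a type I factor $F$ with $\A(I)\subset F\subset\A(O)$. The representation $\pi_O|_F$ is an amplification of the irreducible one, and $P$ acts on its multiplicity space. So $\pi_I$ disintegrates into normal representations $\pi_{I,g}$.

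Compatibility with inclusions and the identity $\pi_{I+1,g}=\pi_{I,g}\circ g$ hold, off a single null set, on countable $\sigma$-weakly dense sets of $G$-finite elements. By normality they hold on the whole algebras. Every interval lies in a rational one, so almost every $X_g$ is a $g$-twisted representation.

Finally, take $J\Subset I^+$, $O\supset I\cup J$ and a unitary $w\in X_+(J)$. On $X\boxtimes Y$,
\[
\pi_{I+1}(\psi_i)L_J(w)=\sum_kL_O(\pi_{I+1}(\psi_k)w)\,u^{\sigma,Y}_{ki}=\sum_{j,k}\pi_I(\psi_j)\,(u^{\sigma,X}_{jk}\boxtimes u^{\sigma,Y}_{ki})\,L_J(w).
\]
This is the last assertion, tested on matrix coefficients.
\end{proof}

\subsection{Equivariantization}

An object of $(\Rep^G(\A))^G$ is an $X\in\Rep^G(\A)$ with a strongly continuous unitary representation $W$ of $G$ such that $W_g\pi_I(x)W_g^*=\pi_I(gx)$. Morphisms are required to intertwine $W$. The group acts on $X_+(I)$ by $g\xi=W_g\xi V_g^*$.

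The action on $X\boxtimes Y$, the braiding and the balance are specified by
\begin{align}
W_gL_I(\xi)&=L_I(g\xi)W_g,\label{eq:eqtensor}\\
\beta^G_{Y,X}L_J(\eta)\xi&=\int_GL_I(g\xi)\,dP_Y(g)\,\eta,\label{eq:eqbraid}\\
\theta^G_X&=\Big(\int_GdP_X(g)\,W_g\Big)e^{-2\pi iL_0}.\label{eq:eqtwist}
\end{align}
In \eqref{eq:eqbraid}, $J\Subset I^+$, $\eta\in Y_+(J)$, and $\xi\in X_+(I)$ is $G$-finite. The integral in \eqref{eq:eqtwist} is first defined on $G$-finite vectors. For finite $G$, these are the structures of \cite[Sec.~2]{MSb}. That they are well defined in general is part of the next theorem.

\begin{theorem}\label{thm:compact}
Let $G$ be any closed subgroup of $\Aut(\A)$. Formulas \eqref{eq:eqtensor}--\eqref{eq:eqtwist} make $(\Rep^G(\A))^G$ a balanced $\mathrm W^*$-tensor category, isomorphic to $\mathcal Z_{\A^G}(\A)$. The functor $X\mapsto X^G$ is an equivalence of balanced $\mathrm W^*$-tensor categories
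\[
(\Rep^G(\A))^G\cong\Rep(\A^G).
\]
\end{theorem}

\begin{proof}
Let $(X,W)$ be equivariant, and put $p=\int_GW_g\,dg$. Condition (J1) is clear. Suppose that $W_g\chi_i=\sum_j\sigma_{ji}(g)\chi_j$, and let $\phi$ be a multiplet of $\bar\sigma$ in $\A(I)$. Then $\chi=\sum_j\pi_I(\phi_j)\chi_j$ is invariant, and $\chi_i=\pi_I(\phi_i^*)\chi$. So every $G$-finite vector is a sum of vectors $\pi_I(x)\chi$ with $x$ $G$-finite and $\chi\in pX$. By Peter--Weyl, (J2) holds.

We have $V_g\in\D(I)$. Moreover $W_g=\Pi_I(V_g)$, since both send $\pi_I(x)\chi$ to $\pi_I(gx)\chi$ for $\chi\in pX$. Conversely, given a Jones projection $p$, the operators $W_g=\Pi_I(V_g)$ are independent of $I$ and form a strongly continuous equivariant structure with $\int W_g\,dg=\Pi_I(e)=p$. A soliton morphism intertwines $W$ if and only if it intertwines $p$.

Propositions \ref{prop:integral} and \ref{prop:iso} now identify $(\Rep^G(\A))^G$ with $\mathcal Z_{\A^G}(\A)$, and $X\mapsto X^G$ with $\mathfrak R$. By Theorem \ref{thm:main}, it remains to check that the structures on $\mathcal Z_{\A^G}(\A)$ satisfy the three formulas.

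Choose a unitary $s\in X_+(I)$ with $\Pi_{I^+}=\Ad s$. Then $gs=s$. Each $\xi\in X_+(I)$ has the form $sx$ with $x\in\A(I)$, and $g\xi=s(gx)$. By \eqref{eq:product},
\[
W_gL_I(sx)=L_I(s)W_g\pi_I(x)=L_I(s(gx))W_g,
\]
which is \eqref{eq:eqtensor}.

Let $x$ be $G$-finite. By \eqref{eq:flat}, the inclusion $I+1\subset J^+$, and \eqref{eq:monodromy},
\[
c_YL_J(\eta)sx=L_I(s)\pi_{I+1}(x)\eta=\int_GL_I(s(gx))\,dP_Y(g)\,\eta,
\]
which is \eqref{eq:eqbraid}.

For $\chi\in pX$, \eqref{eq:monodromy} also gives $\int dP_X(g)W_g\,\pi_I(x)\chi=\pi_{I+1}(x)\chi$. So the integral in \eqref{eq:eqtwist} extends to the unitary $u_X$, and $\theta^G_X=\theta_X$.
\end{proof}

\begin{corollary}\label{cor:twisted}
\begin{enumerate}
\item Every $g\in\Aut(\A)$ has a nonzero $g$-twisted representation.
\item Every irreducible representation of $\A^G$ is contained in the restriction of a $g$-twisted representation of $\A$, for some $g\in G$.
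\item If $G$ is infinite, some nonzero object of $(\Rep^G(\A))^G$ has no nonzero $g$-twisted subrepresentation for any $g$. Hence direct integrals can be replaced by direct sums in Theorem \ref{thm:compact} if and only if $G$ is finite.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Let $\tau$ be the representation \eqref{eq:tau} of $(\A\otimes\A)_\R$, and let $\tau'=\tau\circ(\mathrm{id}\otimes g)$. Then
\[
\tau'_I(gx\otimes1)=\tau'_{I+1}(1\otimes x),\qquad\tau_I(1\otimes x)=\tau_{I+1}(x\otimes1).
\]
By Lemma \ref{lem:basic}(1), the restriction of $\tau'\boxtimes\tau$ to $\A\otimes1$ is $g$-twisted.

(2) Write the representation as $pX$, with $X=\int^\oplus X_g\,d\mu(g)$, and take a unit vector $\chi=(\chi_g)\in pX$. For each Borel set $S$, the compression of $P(S)$ to $pX$ commutes with $\B$. By irreducibility it is the scalar $\int_S\|\chi_g\|^2d\mu$. Hence each product $a$ of elements of the algebras $\B(I)$ satisfies
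\[
\langle a\chi_g,\chi_g\rangle=\|\chi_g\|^2\langle a\chi,\chi\rangle\quad\text{for almost every }g.
\]
Choose countable $\sigma$-weakly dense $*$-subrings of the $\B(I)$, for $I$ rational. Choose $g$ with $\chi_g\neq0$ such that the identity holds for all products of their elements. Then $a\chi\mapsto a\chi_g/\|\chi_g\|$ extends to an isometry $pX\to X_g$. It intertwines $\B$ by normality.

(3) Let $Q$ be as in Lemma \ref{lem:absorbing}, so that $Y\boxtimes Q\cong Q$ for every nonzero $Y\in\Rep^G(\A)$. If $P_Q$ had an atom, then by (1) and Proposition \ref{prop:integral} every point of $G$ would be an atom. This is impossible, since $G$ is uncountable and $Q$ is separable.

Let $X=L^2(G,Q)$, with $(\pi_I(x)f)(k)=\pi^Q_I(k^{-1}x)f(k)$ and $(W_gf)(k)=f(g^{-1}k)$. This is an equivariant $\A^G$-soliton. By \eqref{eq:monodromy}, $(P_X(S)f)(k)=P_Q(k^{-1}Sk)f(k)$. So $P_X$ has no atoms, and $X$ has no nonzero $g$-twisted subrepresentation.
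\end{proof}

\end{document}
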